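\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\text{\sc opt}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\prob}[1]{{\sc #1}}

\title{A Tight Approximation Algorithm for\\ Submodular Machine Covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In \prob{Submodular Machine Covering}, $n$ items have to be distributed among $m$ bins. The value of a bin is given by a monotone submodular function $f$, the same for all bins, and the smallest value is to be maximized. The problem is also known as submodular max-min allocation with identical valuations, and its optimum is the maximin share of a submodular agent. To our knowledge, the best published approximation ratio is $2/5$, while ratios above $1-1/e$ require exponentially many value queries.

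We close this gap. For every fixed $\eps>0$ we give a randomized polynomial-time $(1-1/e-\eps)$-approximation for an arbitrary number of bins. The algorithm builds on the separation of singular from regular coverage that Hellwig and Souza used for \prob{Generalized Bin Covering}. Bins that depend on one large item, or on two, are recovered directly or by a matching. The others are recovered through a modified problem in which items may be split. The solution of the modified problem is made to leave some items unused, and these repair all losses of the rounding.
\end{abstract}

\section{Introduction}

\paragraph{Models and Motivation}
In the classical covering problems a bin is worth the sum of the sizes of its items. We consider items whose contributions may overlap. An instance of \prob{Submodular Machine Covering} consists of a set $J$ of $n$ items, a number $m\le n$ of bins, and a monotone submodular function $f\colon 2^J\to\mathbb{Q}_{\ge0}$ with $f(\emptyset)=0$, given by a value oracle. We seek disjoint sets $S_1,\dots,S_m\subseteq J$ that maximize $\min_i f(S_i)$. The optimum is denoted by $\OPT$, and a $\rho$-approximation returns a solution of value at least $\rho\cdot\OPT$.

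Two applications explain the interest in the problem. In the first, battery-powered sensors are divided into $m$ shifts, $f$ measures what a set of sensors observes, and the weakest shift should be as good as possible~\cite{KRGG}. In the second, $f$ is the valuation of one of $m$ agents who divide indivisible goods. Then $\OPT$ is her \emph{maximin share}, a standard benchmark of fairness, and the problem asks how well she can compute this share and a partition that certifies it.

\paragraph{Our Contribution}
We determine the approximability of the problem in the value oracle model. Theorem~\ref{thm:main} in Section~\ref{sec:alg} gives a randomized $(1-1/e-\eps)$-approximation for every fixed $\eps>0$. This raises the ratio from $0.4$ to about $0.632$. There is no assumption on the number of bins or on the values of single items, and \emph{every} bin reaches the guarantee. The running time is polynomial, although its exponent grows very quickly with $1/\eps$.

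The ratio cannot be improved. This follows from the known lower bound construction for submodular welfare~\cite{MSV} and is not a new result. For completeness, Section~\ref{sec:hard} contains a short proof.

Our starting point is an idea of Hellwig and Souza~\cite{HS}. They divide an optimal bin covering into \emph{singular} bins, which are covered by one oversized item, and \emph{regular} bins. A matching competes with the former. For the latter they solve a modified problem with splittable items and transform its solution back. As their objective is a sum, they may return the better of the two solutions. For a max-min objective both parts have to be recovered simultaneously, without the loss of a single bin. Most of our work goes into this requirement.

\paragraph{Related Work}
For additive $f$, Woeginger~\cite{Woe} gave an approximation scheme. For submodular $f$, Krause et al.~\cite{KRGG} obtained the ratio $1/6$. Work on maximin shares, which also applies to agents with different valuations, improved it to $0.21$~\cite{BK}, to $1/3$~\cite{GHSSY}, and to $10/27$~\cite{BUF}. Boehmer~\cite{Boe} studied identical valuations directly and obtained $2/5$. Our result is restricted to identical valuations as well. For a \emph{constant} number of bins, the ratio $1-1/e-\eps$ is due to Chekuri, Vondr\'ak, and Zenklusen~\cite{CVZ}.

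We use several known tools: the continuous greedy algorithm~\cite{CCPV} and its version for several objectives~\cite{CVZ}, the ellipsoid argument of Carr and Vempala~\cite{CV}, and a theorem of Erd\H{o}s on dense hypergraphs~\cite{Erd}. Lemma~\ref{lem:forest} is the forest rounding of Lenstra, Shmoys, and Tardos~\cite{LST} in the submodular form of Chekuri et al.~\cite{CKKM}. Configurations with a few whole items and a splittable remainder appear in the bin covering scheme of Csirik, Johnson, and Kenyon~\cite{CJK}. That dense fractional packings can be rounded almost without loss, and that a reserve can absorb what remains, are familiar principles of extremal combinatorics~\cite{HR,RRS}.

\paragraph{Notation}
Let $\theta=1-1/e$ and $f(X\mid S)=f(S\cup X)-f(S)$. We omit braces around single items. The indicator vector of $S$ is $\one_S$, and $u(S)=u\cdot\one_S$. For $u\in\mathbb{R}^J_{\ge0}$, the random set $R(u)$ contains each item $x$ independently with probability $1-e^{-u(x)}$. Put $F(S;u)=\E f(S\cup R(u))$ and $F(u)=F(\emptyset;u)$. The following standard facts hold for every monotone submodular function with values in $[0,1]$, also if $f(\emptyset)>0$.
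\begin{enumerate}[(F1)]
\item We have $\partial_xF(u)=\E f(x\mid R(u))$, so $\nabla F(u)\cdot\one_S\ge\E f(S\mid R(u))$. The function $F$ is concave in nonnegative directions, so $F(cu)\ge cF(u)$ for $c\in[0,1]$.
\item Order a set $S$, and let $w(x)$ be the marginal value of $x$ over its predecessors. Then $w(S)\le1$, and $f(S)-f(S\setminus X)\le w(S\cap X)$ for all $X$.
\item If all marginal values are at most $\mu$ and $S$ contains the items independently, then $\operatorname{Var}f(S)\le\E\sum_{x\in S}f(x\mid S-x)^2\le\mu$ by the Efron--Stein inequality.
\end{enumerate}

To \emph{guess} an object means to try all of polynomially many possibilities. We describe continuous greedy processes in continuous time. As in~\cite{CCPV,CVZ}, they are implemented with inverse polynomial step lengths, values and gradients are estimated by sampling, and vectors are rounded down to an inverse polynomial grid. Linear constraints with estimated coefficients are relaxed by the estimation error. All directions have entries in $[0,1]$ and all second derivatives are bounded by $1$, so the total error can be made smaller than any fixed inverse polynomial. Our inequalities leave room for it. We assume that all estimates are accurate, which fails with exponentially small probability, and that $n$ exceeds a constant depending on $\eps$.

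\section{Submodular Machine Covering}\label{sec:alg}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there is a randomized polynomial-time algorithm for \prob{Submodular Machine Covering} that, with high probability, returns a solution of value at least $(1-1/e-\eps)\OPT$.
\end{theorem}

\noindent{\bf Proof outline.}
Suppose that the optimal sets have value $1$. Take many of them, and form a new set by drawing its first large item from one, its second from another, and so on. Together with a fractional share of the small items, the new set has expected value about $\theta$ or more. By the theorem of Erd\H{o}s, there are then large groups of items such that \emph{every} choice of one item per group is good. Our modified problem is a linear program over such configurations (Lemmas~\ref{lem:price} and~\ref{lem:lp}). Because they leave so much choice, a solution can be rounded while losing an arbitrarily small fraction of the bins (Lemma~\ref{lem:round}).

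It remains to lose no bin at all. Since $1/e>1/3$, an optimal set has at most two items without which its value drops below $\theta$. The sets with two such items are recovered by a matching, which three linear constraints protect against the rest of the solution (Lemma~\ref{lem:match}). Of all other items, the modified problem can spare a constant fraction, and this constant does not depend on the accuracy of the rounding. From the spare items we form \emph{spare sets}. Almost every optimal set has one item that covers a bin together with a spare set (Lemma~\ref{lem:seed}), so each lost bin can be replaced. For the few exceptional sets, the help of a spare set creates enough slack to pay for their own rounding.

\medskip
We prove the ratio $\theta-11\eps$, where $1/\eps\ge100$ is an integer. Let
\begin{gather*}
k=\frac2\eps,\qquad \eta=\frac{\eps^2}{6},\qquad \gamma=\frac{\eps^3}{24},\qquad \alpha=\frac\gamma8,\qquad r=\frac{100}{\eps},\qquad \kappa=\frac\alpha r,\\
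\beta=\frac{\kappa\gamma\eps}{100},\qquad \Lambda=\lceil e^{4/\beta}\rceil,\qquad \delta=\frac{\kappa\eps}{150000\Lambda^2},\qquad \xi=\frac{\delta}{10}.
\end{gather*}
After these we choose the integers $C$, $1/\zeta$, $N$, $b_0$, $1/\tau$, $s^*$ in this order, each sufficiently large in terms of the earlier constants. We take $N$ even and $\delta s^*\ge b_0/\tau$. All constants depend only on $\eps$.

\subsection{Singular, Paired, and Regular Coverage}

\begin{observation}\label{obs:single}
We may assume that $f\le1$, that $f(x)<\theta$ for every item $x$, and that $J$ has a partition into $m$ sets of value $1$. It suffices to find $m$ disjoint sets of value at least $\theta-10\eps$.
\end{observation}
\begin{proof}
If $\OPT>0$, then $f(x)\le\OPT\le nf(x)$ for some item $x$. So we can guess $d$ with $d\le\OPT\le(1+\eps)d$ and replace $f$ by $\min\{f/d,1\}$. An item of value at least $\theta$ covers a bin singularly. We remove it together with one bin. This affects only one set of the partition, whose other items can be added to another set. We repeat until no such item or no bin is left.
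\end{proof}

We fix such a partition for the analysis and call its sets \emph{bundles}. A set of value at least $\theta-10\eps$ is \emph{covering}. An item $x$ is \emph{heavy} if $f(x)>1/e$ and \emph{light} otherwise. Let $H$ be the set of heavy items. An item $x$ of a bundle $T$ is \emph{essential} if $f(T-x)<\theta$.

\begin{observation}\label{obs:ess}
Essential items are heavy, and a bundle has at most two of them. If $T$ has two essential items $a,a'$, then $f(\{a,a'\})>2/e$ and the other items of $T$ are light. Otherwise the inessential items of $T$ have joint value at least $1/e$.
\end{observation}
\begin{proof}
An essential item satisfies $f(x)\ge f(x\mid T-x)>1/e$, and $\sum_{x\in T}f(x\mid T-x)\le1<3/e$. With two essential items, submodularity gives $f(\{a,a'\})>2/e$ and $f(T\setminus\{a,a'\})<1-2/e<1/e$. The last claim holds since every item has value less than $\theta$.
\end{proof}

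A bundle with two essential items is \emph{paired}, and these items are its \emph{pair}. Note that $2/e>\theta$. The other bundles are \emph{regular}. Let $s_0$ be the number of regular bundles plus the number of heavy inessential items. The regular bundles contain at most $s_0$ heavy items. The algorithm guesses $s_0$.

Whether an item is small depends on the other items in its bin. We therefore let every item play two roles, and cap its contribution in the second. For a monotone submodular $h\colon2^J\to[0,1]$ and $\mu>0$ define
\[
g_\mu(L,Y)=\min_{X\subseteq Y}\bigl(h(L\cup(Y\setminus X))+\mu|X|\bigr),\qquad G_\mu(L;y)=\E\,g_\mu(L,R(y)).
\]
The function $h$ will be clear from the context.

\begin{observation}\label{obs:cap}
As a function on two disjoint copies of $J$, $g_\mu$ is monotone, submodular, and computable in polynomial time. Elements of the second copy have marginal value at most $\mu$. We have $g_\mu(L,Y)\le h(L\cup Y)$, with equality if $h(x\mid L)\le\mu$ for all $x\in Y$.
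\end{observation}
\begin{proof}
The function $\hat h(L,Y)=h(L\cup Y)$ is monotone and submodular. Let $w$ be $1$ on the first copy and $\mu$ on the second. Then $g_\mu(S)=\min_{S'\subseteq S}(\hat h(S')+w(S\setminus S'))$, which can be evaluated by submodular minimization. Taking the union and the intersection of two minimizers proves submodularity, and restricting a minimizer to a subset proves monotonicity. The bound on the marginal values and the inequality are immediate. Under the last assumption, deleting $X$ costs at most $\mu|X|$.
\end{proof}

\begin{lemma}[cf.~\cite{LST,CKKM}]\label{lem:forest}
Let $\varphi_1,\varphi_2,\dots$ be polynomially many monotone submodular functions, where $\varphi_i$ has marginal values at most $\mu_i\le1$. Let $q_i\in[0,1]^J$ satisfy $\sum_iq_i\le\one$, and let $V_i$ be the expected value of $\varphi_i$ when each $x$ is present independently with probability $q_i(x)$. In polynomial time we can find disjoint sets $Y_i\subseteq\operatorname{supp}q_i$ with $\varphi_i(Y_i)\ge V_i-\mu_i-\eps$.
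\end{lemma}
\begin{proof}
Join $i$ to $x$ if $q_i(x)>0$. On a cycle of this bipartite graph, alternately raise and lower the entries, preserving the sum at each item. If the partial derivatives are positive, the rates can be chosen so that the derivative of $V_i$ vanishes for all indices on the cycle but one. Choose the orientation that makes the last derivative nonnegative. Each $V_i$ is convex along this line, because it is multilinear with nonpositive mixed derivatives and one of its entries rises while one falls. So we can move until an entry vanishes without decreasing any $V_i$. We use positive estimates in place of the partial derivatives. This costs at most twice the estimation error per step, and each step deletes an edge.

Once the graph is a forest, root each nontrivial tree at an index and give every item to its parent. Each index receives all items of its current support except at most one.
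\end{proof}

\begin{lemma}\label{lem:small}
If $s_0<s^*$, then $m$ disjoint covering sets can be found in polynomial time.
\end{lemma}
\begin{proof}
We follow~\cite{CVZ}, with $h=f$. For each regular bundle $T$ guess a set $K_T\subseteq T$ that consists of its heavy items and at most $1/\eps$ further items, such that $f(x\mid K_T)\le\eps$ for all $x\in T$. Greedy selection shows that it exists. Start with $y_T=0$. For one unit of time, move the $y_T$ in directions $v_T\ge0$ that are supported on the light unguessed items and satisfy
\[
\textstyle\sum_Tv_T\le\one,\qquad \nabla G_\eps(K_T;y_T)\cdot v_T\ge1-G_\eps(K_T;y_T)\quad\text{for all }T.
\]
By (F1) and Observation~\ref{obs:cap}, the choice $v_T=\one_{T\setminus K_T}$ is feasible. At the end $G_\eps(K_T;y_T)\ge\theta-\eps$, and Lemma~\ref{lem:forest} extends all $K_T$ to disjoint covering sets. The pairs of the paired bundles are untouched. A maximum matching among the unguessed heavy items, with an edge for every covering pair, supplies the remaining sets.
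\end{proof}

\subsection{The Modified Problem}

In this subsection and the next we are given a number $s\ge s^*$ and a partition of $J$ into at most five \emph{classes}, one of which is $J\setminus H$. A vector $y\ge0$ is \emph{thin} if $y\le\zeta\one$ and $y(H)\le\zeta s$.

\begin{definition}
A \emph{column} for a monotone submodular $h\colon2^J\to[0,1]$ is of one of two kinds.
\begin{itemize}
\item A \emph{flexible} column has a thin vector $y$ and disjoint \emph{slots} $A_1,\dots,A_q$, where $0\le q\le k$. Each slot consists of $C$ items of one class. Every \emph{transversal} $L$, that is, every set with one item from each slot, satisfies $G_\eps(L;y)\ge\theta-4\eps$. The \emph{load} of the column is $y+\sum_i\one_{A_i}/C$.
\item A \emph{rigid} column has a thin vector $y$ and a set $K$ with $1\le|K|\le k$ and $G_\eps(K;y)\ge\theta-4\eps$. Its load is $2y+\one_K$, and its only transversal is $K$.
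\end{itemize}
A \emph{plan} $\lambda$ assigns weights $\lambda_c\ge0$ to polynomially many columns. Its \emph{weight} is $\sum_c\lambda_c$, and $\load(\lambda)$ is the weighted sum of their loads. Its \emph{rigid load} is $\sum_{c\text{ rigid}}\lambda_c\one_{K_c}$.
\end{definition}

A \emph{hidden family} for $h$ on $J'\subseteq J$ is a family $\mathcal T$ of disjoint subsets of $J'$, each with $h(T)=1$, whose union $U$ contains at most $s$ heavy items. The algorithm knows $h$, $J'$, and $|\mathcal T|$, but not $\mathcal T$. Let $Q$ be the set of all $x\in T\in\mathcal T$ with $h(T-x)\ge\theta$, and put
\[
\ell_{\mathcal T}=\one_U-\gamma\one_Q .
\]
A plan for $h$ \emph{serves} $\mathcal T$ if its load is supported on $J'$, its rigid load is at most $\eta\one$, and, provided that $|\mathcal T|\ge b_0$, its weight is $(1-\delta)|\mathcal T|$. Convex combinations of such plans serve $\mathcal T$ as well.

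\begin{lemma}\label{lem:price}
Given prices $p\in\mathbb{Q}^J_{\ge0}$, we can compute in polynomial time a plan $\lambda$ that serves $\mathcal T$ and satisfies $p\cdot\load(\lambda)\le p\cdot\ell_{\mathcal T}$.
\end{lemma}
\begin{proof}
Let $b=|\mathcal T|$. If $b<b_0$, take the empty plan. Otherwise we first construct a plan using $\mathcal T$, and then explain how to find one without it.

\emph{Batches.} For $T\in\mathcal T$, start with the empty set and add items of $T$ of marginal value more than $\eps$ as long as possible. Do the same a second time, again from the empty set, with the items of $T$ not yet chosen. Let $L$ be the union of the two sets and $Y=T\setminus L$. Then $|L|\le k$ and $Y\subseteq Q$. Deleting an item of $L$ leaves one of the two sets intact. So Observation~\ref{obs:cap} gives
\begin{equation}\label{eq:layers}
g_\eps(L,Y)=1,\qquad g_\eps(L-x,Y)=h(T-x)\ge\theta\quad\text{for }x\in L\cap Q .
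\end{equation}

Let $P=p(U)$ and $\delta'=\delta/4$. Discard the at most $\delta'b$ sets of price more than $P/(\delta'b)$. In each other set, order $L$ and round the prices of its items up to multiples of $\delta'P/(kb)$. If $P=0$, no rounding is needed. The \emph{signature} of the set lists, for each position in $L$, the rounded price, the class, and whether the item is in $Q$. The number of signatures is bounded in terms of $k$ and $\delta$. Group sets of equal signature into \emph{batches} of $N$ sets. As $b\ge b_0$, at most $\delta'b$ sets are left over, and we discard them too.

Fix a batch $(L_j,Y_j)_{j\le N}$. Let $E_i$ be the set of its $N$ items in position $i$, for $i=1,\dots,q$. Put $a=\frac1N\sum_j\one_{L_j}$ and $\bar y=\frac1N\sum_j\one_{Y_j}$. Choose $\omega$, either zero or an integer power of $1+\eps$, with $(1-2\eps)p\cdot\bar y\le\omega\le(1-\eps)p\cdot\bar y$. The polytope
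\[
\Pi=\{v\in[0,1/N]^{J'} : v(H)\le s/N,\ p\cdot v\le\omega\}
\]
contains $(1-2\eps)\bar y$. Let $\hat G(a',y)=\E\,g_\eps(R(a'),R(y))$, with the two random sets independent.

\emph{A flexible column.} Start with $y=0$. At time $t\in[0,1]$, move $y$ in the direction $v\in\Pi$ that maximizes $\nabla_y\hat G(ta,y)\cdot v$. Averaging (F1) over the batch and using~\eqref{eq:layers} yields
\[
\frac{d}{dt}\hat G(ta,y)\ge(1-2\eps)\,\nabla\hat G(ta,y)\cdot(a,\bar y)\ge(1-2\eps)\bigl(1-\hat G(ta,y)\bigr).
\]
Thus we end with $y\in\Pi$ and $\hat G(a,y)\ge\theta-2\eps$. Every monotone submodular $\varphi$ satisfies
\[
\E\varphi\bigl(R(\one_{E_i}/N)\bigr)\le\varphi(\emptyset)+\frac1N\sum_{x\in E_i}\varphi(x\mid\emptyset)=\frac1N\sum_{x\in E_i}\varphi(x).
\]
We apply this to one position after another. It follows that a uniformly random $L\in E_1\times\dots\times E_q$ has $\E\,G_\eps(L;y)\ge\theta-2\eps$. Hence at least an $\eps$-fraction of these tuples have $G_\eps(L;y)\ge\theta-3\eps$. By the theorem of Erd\H{o}s~\cite{Erd}, if $N$ is large in terms of $k$, $C$, and $\eps$, then every subset of $E_1\times\dots\times E_q$ of density at least $\eps$ contains a product $A_1\times\dots\times A_q$ with all $|A_i|=C$. This is our flexible column.

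\emph{Rigid columns.} Run the same process with $a$ replaced by $0$, for time $3/\eps$. Since $\hat G\le1$, its derivative is at most $\eps/3$ at some time. The vector $y'$ at that time satisfies $\nabla_y\hat G(0,y')\cdot\bar y\le\eps/2$ and $p\cdot y'\le(3/\eps)p\cdot\bar y$. Both $y$ and $y'$ are thin because $N$ is large. By Markov's inequality we can select $N/2$ indices $j$ with $\nabla_y\hat G(0,y')\cdot\one_{Y_j}\le\eps$. For each of them and each $x\in L_j\cap Q$, submodularity and~\eqref{eq:layers} give
\[
G_\eps(L_j-x;y')\ge g_\eps(L_j-x,Y_j)-\eps\ge\theta-\eps .
\]
So $L_j-x$ and $y'$ form a rigid column. If $L_j-x$ is empty, we regard it as a flexible column without slots, which only lowers the load.

\emph{Weights.} Give each of the columns just constructed weight $2\gamma$. Give the flexible column of the batch the weight that brings the total to $N$. The rigid load is at most $2k\gamma=\eta$, and the rigid sets of different batches are disjoint. A position whose items are in $Q$ is used with total weight $(1-\gamma)N$, and every other position with weight $N$. The vectors $y$ and $y'$ cost at most
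\[
N(1-\eps)\,p\cdot\bar y+Nk\gamma\cdot\frac6\eps\,p\cdot\bar y=N(1-\eps/2)\,p\cdot\bar y\le(1-\gamma)\sum_jp(Y_j).
\]
Over all batches, rounding the prices adds at most $\delta'P$. So the total price is at most $p\cdot\ell_{\mathcal T}+\delta'P\le(1+2\delta')p\cdot\ell_{\mathcal T}$, and the total weight is at least $(1-2\delta')b$. Scaling down to weight $(1-\delta)b$ gives the desired plan.

\emph{Computation.} The two processes depend only on $a$ and $\omega$, for which there are polynomially many choices. We try all of them, all stopping times, and all choices of slots and rigid sets. We keep the columns whose estimated values are at least $\theta-3.5\eps$. A linear program then finds the cheapest plan on these columns that serves $\mathcal T$.
\end{proof}

\begin{lemma}\label{lem:lp}
Let $\mathcal T_1,\mathcal T_2$ be hidden families, possibly empty and possibly for different functions. Let $c_1,c_2\ge0$ be rational, and let $\mathcal D$ be an explicitly given polytope in variables $(\ell,z)$ with $\ell\in\mathbb{R}^J$. In polynomial time we can either report failure, or find $(\ell,z)\in\mathcal D$ and plans $\lambda_i$ serving $\mathcal T_i$ with $\sum_ic_i\load(\lambda_i)\le\ell$. Failure does not occur if $(\sum_ic_i\ell_{\mathcal T_i},z^*)\in\mathcal D$ for some $z^*$.
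\end{lemma}
\begin{proof}
We run the ellipsoid method over the vectors $p\ge0$, as in~\cite{CV}. At a point $p$, compute plans by Lemma~\ref{lem:price} and put $\ell'=\sum_ic_i\load(\lambda_i)$. Also compute a vertex $(\ell,z)$ of $\mathcal D$ that maximizes $p\cdot\ell$. If $z^*$ exists, then $p\cdot\ell'\le p\cdot\ell$. If this inequality fails, or if $\mathcal D$ is empty, report failure. Otherwise $p$ violates the inequality $p\cdot(\ell'-\ell)\ge1$, which we use as a cut.

The encoding length of the cuts is bounded independently of $p$. Indeed, thin vectors lie on a fixed grid, and $p$ enters the last linear program in Lemma~\ref{lem:price} only through its objective. So polynomially many cuts form a system without a solution $p\ge0$. By Farkas' lemma, some convex combination of their vectors $\ell'-\ell$ is nonpositive. We take the same combination of the plans and of the vertices.
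\end{proof}

\subsection{Transforming a Solution of the Modified Problem}

A \emph{pinned bin} for $h$ is a pair $(K,y)$ with $G_\tau(K;y)\ge\theta-3\eps$. Here $y$ need not be thin, and the cap is $\tau$ rather than $\eps$. Pinned bins will represent a constant number of bundles whose large items have been guessed.

\begin{lemma}\label{lem:round}
Suppose we are given two plans of total rigid load at most $3\eta\one$, fewer than $b_0$ pinned bins $(K_i,y_i)$, and polynomially many vectors $v_j\ge0$. Let $\ell$ be the sum of the two loads, the $y_i$, and the $v_j$. Assume $\ell\le\one$ and $\ell(H)\le s$. In randomized polynomial time we can compute a collection of pairwise disjoint sets such that (a) holds, and (b)--(d) hold with probability at least $0.9$.
\begin{enumerate}[(a)]
\item For each $j$ there is a set $W_j=W_j^\circ\setminus\Phi$. Here $W_j^\circ$ contains each item $x$ independently with probability at least $v_j(x)/2$. The set $\Phi$ is independent of $W_j^\circ$ and contains each item with probability at most $3\eta$.
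\item For each plan of weight $b\ge b_0/2$ there are at least $(1-\delta)b$ sets in the support of its load whose value, under the function of the plan, is at least $\theta-7\eps$.
\item For each pinned bin there is a set $Y_i\subseteq\operatorname{supp}y_i$ with $h(K_i\cup Y_i)\ge\theta-7\eps$.
\item For each class $B\subseteq H$, all sets together contain at most $\ell(B)+\delta s$ items of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiply the weights of the plans, the $y_i$, and the $v_j$ by $1-4\xi$. By (F1), the pinned bins retain value at least $\theta-4\eps$. Write the new load of an item $x$ as $\rho_x+\sigma_x+\phi_x+\chi_x\le1-4\xi$. The four terms come from the rigid sets, from the slots, from the vectors of columns and pinned bins, and from the $v_j$.

\emph{Drawing columns.} Independently, draw each flexible column $c$ a Poisson number of times with mean $\lambda_c$, and each rigid column with mean $2\lambda_c$. When we condition on a particular draw, the other draws keep their original distribution.

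For a rigid column $c$, let $\mathcal N_c$ be the set of rigid columns whose sets meet $K_c$, including $c$. Then $\lambda(\mathcal N_c)\le3k\eta=\eps$. With probability $2\lambda_ce^{-2\lambda(\mathcal N_c)}\ge\lambda_c$, column $c$ is drawn once and no other member of $\mathcal N_c$ is drawn. In this event we \emph{keep} it according to an independent coin, chosen so that the indicator $X_c$ of keeping $c$ has mean exactly $\lambda_c$. All flexible draws are kept. The kept rigid sets are disjoint, so their union $\Phi$ contains $x$ with probability $\rho_x$.

If $c\ne c'$ and their sets meet, then $X_cX_{c'}=0$. If their sets are disjoint, then
\[
\operatorname{Cov}(X_c,X_{c'})=\lambda_c\lambda_{c'}\bigl(e^{2\lambda(\mathcal N_c\cap\mathcal N_{c'})}-1\bigr)\le4\lambda_c\lambda_{c'}\lambda(\mathcal N_c\cap\mathcal N_{c'}).
\]
The sum of the right-hand side over $c'$ is at most $4\eps^2\lambda_c\le\lambda_c$. Hence all coefficients $a_c\ge0$ satisfy
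\begin{equation}\label{eq:var}
\operatorname{Var}\sum_ca_cX_c\le2\bigl(\max_ca_c\bigr)\sum_ca_c\lambda_c .
\end{equation}
The same bound holds for the independent Poisson variables.

\emph{Labels.} Independently of each other and of the draws, the items receive labels. Item $x$ gets label $j$ with probability $v_j(x)$, the label \emph{fluid} with probability $\phi_x+\xi$, and the label \emph{slot} otherwise. Let $W_j^\circ$ be the set of items with label $j$. This gives (a).

\emph{Slots.} An item is \emph{available} if it has the label slot and is not in $\Phi$. This has probability $\pi_x=(1-\rho_x)(1-\chi_x-\phi_x-\xi)\ge\sigma_x+3\xi$. It is \emph{overbooked} if it lies in more than $C(\sigma_x+\xi)$ drawn slots. Each drawn slot claims the amount $(1+\xi)/(C\pi_x)$ of each of its items that is available and not overbooked. The total claim on any item is at most $1$. A slot \emph{fails} if its claims sum to less than $1$.

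Fix a drawn slot $A$. The sum of $1/(C\pi_x)$ over the available $x\in A$ has mean $1$. Given $\Phi$, its variance is at most $1/(C\xi^2)$. By~\eqref{eq:var}, its conditional mean has variance at most $4k/C$. By Chebyshev's inequality, an item of $A$ is overbooked with probability at most $4/(C\xi^2)$. So overbooked items account for $O(1/(C\xi^3))$ of the sum in expectation. The slot does not fail if the rest of the sum is at least $1-\xi/2$. It therefore fails with probability $O(k/(C\xi^4))$.

\emph{Fluid items.} Let $\hat\phi$ be the sum of the vectors of all draws and all pinned bins. Its mean is $\phi$; this is the reason for the factor $2$ in the load of a rigid column. Item $x$ is \emph{crowded} if $\hat\phi_x>\phi_x+\xi$. By thinness this has probability at most $4\zeta/\xi^2$, even conditioned on a particular draw. A draw or pinned bin with vector $y$ claims the amount
\[
q(x)=\frac{1-e^{-y(x)}}{\phi_x+\xi}
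\]
of each fluid item $x$ that lies in no drawn rigid set, except that draws do not claim crowded items. Again the total claim on any item is at most $1$.

Fix a draw and one of its transversals $L$. For $S\subseteq J$, let $V(S)$ be the expectation of $g_\eps(L,\cdot)$ when each $x\in S$ is present independently with probability $q(x)$. The function $V$ is monotone and submodular, with marginal values at most $\mu=\zeta/\xi$. The set $S$ of all fluid items satisfies $\E V(S)=G_\eps(L;y)$, and $\operatorname{Var}V(S)\le\mu$ by (F3).

Condition on $S$ and take the weights $w\le\mu$ of (F2). We bound the weight of the unclaimed items of $S$. The draw's own rigid set, if it has one, weighs at most $k\mu$. The total weight of the other drawn rigid sets has mean at most $6\eta=\eps^2$ and variance at most $k\mu$. The crowded items have expected weight at most $4\zeta/\xi^2$. Thus the set of claimed items has $V$-value below $\theta-5\eps$ with probability
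\[
O\bigl(k\mu/\eps^2+\zeta/(\eps\xi^2)\bigr).
\]
A draw \emph{fails} if this happens for one of its at most $C^k$ transversals, or if one of its slots fails. By choosing first $C$ and then $1/\zeta$ large, we make this probability at most $\delta/1000$.

For a pinned bin the same argument applies with $g_\tau(K_i,\cdot)$ and $\mu=\tau$, and crowded items cause no loss. So by the choice of $\tau$, with probability at least $0.99$ all pinned bins have claims of value at least $\theta-5\eps$.

\emph{Assignment.} By~\eqref{eq:var} and the choice of $b_0$, a plan of original weight $b\ge b_0/2$ has at least $(1-6\xi)b$ kept draws with probability at least $0.99$. By Markov's inequality, at most $4\xi b$ of its draws fail with probability at least $0.99$. Consider the kept draws that do not fail. The claims of their slots contain a fractional matching that saturates these slots. Hence a bipartite matching gives each slot its own available item, and this fixes a transversal for each draw.

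Now apply Lemma~\ref{lem:forest} to the fluid items outside $\Phi$, with the claims and the capped functions of these draws and of the pinned bins. For each class $B\subseteq H$ we add a dummy function $|\cdot\cap B|$, which holds the unclaimed fractions of these items in $B$. Items assigned to a dummy remain unused. This proves (b) and (c).

For (d), count the items of $B$ in kept rigid sets, the drawn slots within $B$, and the items of $B$ in the sets $W_j^\circ$, and add $\hat\phi(B)$. The four terms have total mean at most $\ell(B)\le s$. By~\eqref{eq:var} and thinness, each has variance at most $2(k+\zeta s)s$. Given the draws, the fluid claims on $B$ are bounded by a sum of independent $[0,1]$-variables of mean at most $\hat\phi(B)$. Because of the dummy, the number of fluid items used in $B$ exceeds these claims by at most $2$. Chebyshev's inequality gives (d) with probability at least $0.99$, since $1/\zeta$ and $s^*$ are large.
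\end{proof}

\subsection{Protecting the Pairs}

There may be far more paired bundles than regular ones. Then we cannot afford to lose even a $\delta$-fraction of them. The next lemma shows that their matching survives if the rest of the solution respects three cardinality bounds.

For a vertex $a$ of a graph, let $\Gamma(a)$ be the set of vertices not adjacent to $a$, including $a$. Let $B(a)$ be the set of vertices adjacent to at least half of $\Gamma(a)$.

\begin{lemma}\label{lem:match}
Let $\mathcal G$ be a graph on $H$. Let $\mathcal P$ be a matching of size $m_2\ge1$ such that every vertex is adjacent to an end of every edge of $\mathcal P$. Then each set $B(a)$ meets every edge of $\mathcal P$. Moreover, there are vertices $a_1,a_2$ with the following property. If $X\subseteq H$ and $d\ge0$ satisfy
\[
|X|\le m_2/100,\qquad |H\setminus X|\ge2m_2-d,\qquad |B(a_j)\setminus X|\ge m_2-d\quad(j=1,2),
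\]
then $\mathcal G-X$ has a matching with at least $m_2-d-1$ edges, at most $3|X|$ of which are outside $\mathcal P$.
\end{lemma}
\begin{proof}
The neighborhoods of the two ends of an edge of $\mathcal P$ cover $\Gamma(a)$. This proves the first claim.

Let $n_0=|H|-m_2\ge m_2$. Every degree is at least $m_2$, so $|\Gamma(a)|\le n_0$ for all $a$. Call an independent set \emph{large} if it has at least $0.9n_0$ vertices. Take a maximal family of disjoint large independent sets $I_j$. It has at most two members, since $|H|\le2n_0$. Choose $a_j\in I_j$, and choose $a_j$ arbitrarily if there is no $I_j$.

Suppose that the matching number $\nu$ of $\mathcal G-X$ is less than $m_2-d-1$. By the Tutte--Berge formula, there is a set $S$ with $\nu=|S|+\sum_Z\lfloor|Z|/2\rfloor$, where $Z$ runs over the components of $\mathcal G-X-S$. At least $|H\setminus X|-2\nu\ge3$ components are odd. Put $\Delta=m_2-|S|$. The degree bound gives $|Z|-1\ge\Delta-|X|$ for every component. Therefore
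\[
\Delta\ge\sum_Z\lfloor|Z|/2\rfloor\ge\tfrac32(\Delta-|X|),
\]
and so $\Delta\le3|X|$. Thus at most $9|X|$ vertices lie in components with more than one vertex. The singleton components form an independent set $I$ with $|I|\ge n_0-10|X|\ge0.9n_0$.

By maximality, $I$ shares a vertex $c$ with some $I_j$. Both sets lie in $\Gamma(c)$, so $|I\cap I_j|\ge0.8n_0$. Since $I_j\subseteq\Gamma(a_j)$, we get $|\Gamma(a_j)\setminus I|\le0.2n_0$. A vertex of $B(a_j)$ has at least $0.45n_0$ neighbors in $\Gamma(a_j)$, and hence a neighbor in $I$. It follows that $B(a_j)\setminus X\subseteq S$. Then $\nu\ge|S|\ge m_2-d$, a contradiction.

Finally, let $M_0$ consist of the edges of $\mathcal P$ that avoid $X$. We can reach size $\lceil m_2-d-1\rceil$ from $M_0$ along at most $|X|$ disjoint augmenting paths. Replace each by a shortest augmenting path on a subset of its vertices, say $x,u_1,v_1,\dots,u_t,v_t,x'$ with $u_iv_i\in M_0$. Suppose $t\ge3$. By minimality, $x$ is not adjacent to $u_2$, and $x'$ is not adjacent to $v_2$. The assumption on $\mathcal P$ then makes $x,v_2,u_2,x'$ a shorter augmenting path. So $t\le2$, and each path brings at most three new edges.
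\end{proof}

\subsection{Covering All Bins}

By Lemma~\ref{lem:small} we may assume $s_0\ge s^*$. Figure~\ref{fig:alg} lists the algorithm, whose Steps~2--6 we now specify.

\begin{figure}[h]
\fbox{\begin{minipage}{0.96\textwidth}
\begin{enumerate}[{Step }1.]
\item Normalize $f$ and cover bins singularly. Guess $s_0$. If $s_0<s^*$, use Lemma~\ref{lem:small}.
\item Choose a sampling rate $u_1$ for the light items. Guess the constraints that protect the pairs.
\item Compute a plan $\lambda_0$ that leaves room for a second sampling rate $u_2$.
\item Determine the seeds. Solve the modified problem again, treating the bundles without a seed separately.
\item Mix the solutions of Steps~3 and~4. Round the mixture and draw the spare sets.
\item Match the remaining heavy items. Complete all missing bins with spare sets.
\end{enumerate}
\end{minipage}}
\caption{The algorithm of Theorem~\ref{thm:main}.}\label{fig:alg}
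\end{figure}

\noindent{\bf Step 2.}
The function $t\mapsto F(t\one_{J\setminus H})$ is bounded by $1$, and $\beta\ln\Lambda\ge4$. So its derivative cannot exceed $\beta/(2t)$ throughout $[\beta/(\Lambda s_0),\beta/s_0]$. Hence we can find $D_1$ such that $u_1=\one_{J\setminus H}/D_1$ satisfies
\begin{equation}\label{eq:D1}
s_0\le\beta D_1\le\Lambda s_0,\qquad \nabla F(u_1)\cdot\one_{J\setminus H}\le\beta D_1 .
\end{equation}
Put $s'=3\beta D_1/\eps$ and $s=500s'$. Call a paired bundle with pair $\{a,a'\}$ \emph{settled} if $F(\{a,a'\};u_1)\ge1-\eps$. By (F1), Observation~\ref{obs:ess}, and~\eqref{eq:D1}, at most $\beta D_1/\eps$ paired bundles are not settled. So at most $s'$ bundles are not settled, and they contain at most $s'$ heavy items. If fewer than $200s'$ bundles are settled, we declare that none is.

Let $\mathcal P$ be the set of pairs of the settled bundles, and $m_2=|\mathcal P|$. Let $\mathcal A$ be the family of all other bundles. Then $|\mathcal A|\le s$, and $\mathcal A$ contains exactly $|H|-2m_2\le s$ heavy items. Thus $\mathcal A$ is a hidden family for $f$ on $J$. From now on, $Q$ is its set of inessential items. Moreover,
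\begin{equation}\label{eq:m2}
m_2=0,\qquad\text{or}\qquad m_2\ge200s'\ \text{ and }\ |H|-2m_2\le s'.
\end{equation}

Let $\mathcal G$ join two heavy items $x,x'$ if the estimate of $F(\{x,x'\};u_1)$ is at least $\theta$. Every pair $\{a,a'\}\in\mathcal P$ is an edge. For any other heavy item $x$, submodularity gives
\[
F(\{a,x\};u_1)+F(\{a',x\};u_1)\ge(1-\eps)+1/e>2(\theta+\eps).
\]
So Lemma~\ref{lem:match} applies if $m_2>0$. We guess $m_2$, $a_1$, and $a_2$, and put $B_j=B(a_j)$. If $m_2=0$, we put $B_j=H$. The classes are $J\setminus H$ and the at most four parts into which $B_1$ and $B_2$ divide $H$. Let $\mathcal C$ be the polytope of all $c\in[0,1]^J$ with
\[
c(x)\le1-2\alpha\ \ (x\notin H),\qquad c(H)\le|H|-2m_2,\qquad c(B_j)\le|B_j|-m_2\ \ (j=1,2).
\]
Light items are inessential, and each $B_j$ meets every pair of $\mathcal P$. Therefore
\begin{equation}\label{eq:witness}
\ell_{\mathcal A}+\tfrac\gamma2\one_Q\in\mathcal C .
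\end{equation}

\noindent{\bf Step 3.}
We use the slack in~\eqref{eq:witness} to build a sample to which the inessential items add very little.

\begin{lemma}\label{lem:spare}
In polynomial time we can compute $D_2\in[s_0/\Lambda,s_0]$, a vector $u_2\ge0$, and a plan $\lambda_0$ serving $\mathcal A$ such that, with $u=u_1+u_2$,
\[
\load(\lambda_0)+D_2u_2\in\mathcal C,\qquad \nabla F(u)\cdot\one_Q\le3\beta D_2/\gamma .
\]
\end{lemma}
\begin{proof}
Start with $u=u_1$. At each time $t$ we ask Lemma~\ref{lem:lp} for a plan $\lambda$ serving $\mathcal A$ and a vector $z\ge0$ with $\load(\lambda)+z\in\mathcal C$, and we move $u$ in direction $z$. For $t<1/s_0$ we require $z=0$, which is feasible by~\eqref{eq:witness}. From then on we require $\nabla F(u)\cdot z\ge\beta/t$.

We stop at the first failure. It occurs at some time $t\le\Lambda/s_0$, since otherwise $F(u)$ would exceed $1$. By~\eqref{eq:witness}, the vector $z=\frac\gamma2\one_Q$ violates the requirement at that time. With $D_2=1/t$, this gives the second claim. The vector $D_2u_2$ is the time average of the directions, and we let $\lambda_0$ be the time average of the plans.
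\end{proof}

By~\eqref{eq:D1} we have $s\le1500\Lambda^2D_2/\eps$. Hence
\begin{equation}\label{eq:error}
b_0/\tau\le\delta s\le\kappa D_2/100,\qquad D_2\le D_1 .
\end{equation}

\noindent{\bf Step 4.}
Draw $O(n/\eps^2)$ independent copies $R_i$ of $R(u)$, and let $h(S)$ be the average of the values $f(S\cup R_i)$. The function $h$ is monotone and submodular, and $h(T)=1$ for all bundles. By Hoeffding's inequality we may assume $|h(S)-F(S;u)|\le\eps$ for all $2^n$ sets $S$. An item $x$ with $h(x)\ge\theta$ is a \emph{seed}. Seeds are the items that cover a bin singularly with respect to $h$. Let $\mathcal B$ be the family of bundles without a seed. The algorithm guesses $b=|\mathcal B|$.

\begin{lemma}\label{lem:seed}
We have $\mathcal B\subseteq\mathcal A$ and $b\le3\kappa D_2/100$. Every $x\in T\in\mathcal B$ satisfies $h(T-x)\ge\theta$.
\end{lemma}
\begin{proof}
Consider the inessential parts of the regular bundles and the single heavy inessential items. These are $s_0$ subsets of $Q$, each of value at least $1/e$, and no item lies in more than two of them. By (F1) and Lemma~\ref{lem:spare},
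\[
s_0\bigl(1/e-F(u)\bigr)\le6\beta D_2/\gamma\le\eps s_0 .
\]
So $h(\emptyset)\ge1/e-2\eps$.

Let $K$ be the set of essential items of a bundle. We have $F(K;u)\ge1-\eps$ for all settled bundles. By (F1), this also holds for all but at most $3\beta D_2/(\gamma\eps)=3\kappa D_2/100$ bundles of $\mathcal A$. Each such bundle contains a seed. This is clear for $|K|\le1$, and for $K=\{a,a'\}$ it follows from
\[
h(a)+h(a')\ge h(K)+h(\emptyset)\ge1+1/e-4\eps>2\theta .
\]
Finally, if $x$ is not a seed, then $h(T-x)\ge1-h(x)+h(\emptyset)\ge2/e-2\eps>\theta$.
\end{proof}

Let $J'$ be the set of items that are not seeds. We distinguish two cases.

Case $b\ge b_0$. The family $\mathcal B$ is hidden for $h$ on $J'$. By Lemma~\ref{lem:seed}, $\ell_{\mathcal B}$ equals $1-\gamma$ on \emph{all} its items. So $\ell_{\mathcal A\setminus\mathcal B}+(1+\gamma/2)\ell_{\mathcal B}$ is at most the vector in~\eqref{eq:witness}. Lemma~\ref{lem:lp} yields a plan $\lambda_1$ for $f$ serving $\mathcal A\setminus\mathcal B$ and a plan $\lambda_2$ for $h$ serving $\mathcal B$ with
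\[
\load(\lambda_1)+(1+\gamma/2)\load(\lambda_2)\in\mathcal C .
\]
There are no pinned bins in this case.

Case $b<b_0$. For each $T\in\mathcal B$, guess $K_T\subseteq T$ with $|K_T|\le1/\tau$ and $h(x\mid K_T)\le\tau$ for all $x\in T$. Run the process of Lemma~\ref{lem:small} for $h$, with the following choice of directions. At each time, Lemma~\ref{lem:lp} supplies a plan $\lambda$ for $f$ serving $\mathcal A\setminus\mathcal B$ and directions $v_T\ge0$, supported on the unguessed items of $J'$, with
\[
\load(\lambda)+\textstyle\sum_Tv_T\in\mathcal C,\qquad \nabla G_\tau(K_T;y_T)\cdot v_T\ge(1-\gamma)\bigl(1-G_\tau(K_T;y_T)\bigr).
\]
It does not fail, as the choice $v_T=(1-\gamma)\one_{T\setminus K_T}$ shows. Let $\lambda_1$ be the time average of the plans, and let $\lambda_2$ be empty. At the end $G_\tau(K_T;y_T)\ge\theta-\eps$ and $\load(\lambda_1)+\sum_Ty_T\in\mathcal C$.

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
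It remains to carry out Steps~5 and~6.

\emph{Rounding.} We apply Lemma~\ref{lem:round} to the following input:
\begin{itemize}
\item the plan $\alpha\lambda_0+(1-\alpha)\lambda_1$ for $f$ and the plan $(1-\alpha)(1+\gamma/2)\lambda_2$ for $h$;
\item the pinned bins $(K_T,(1-\alpha)y_T)$, if $b<b_0$;
\item $\lfloor\kappa D_1\rfloor$ vectors $ru_1$ and $\lfloor\kappa D_2\rfloor$ vectors $ru$.
\end{itemize}
The vectors in the last line sum to at most $2\alpha\one_{J\setminus H}+\alpha D_2u_2$. So the total load $\ell$ is at most a point of $\mathcal C$ plus $2\alpha\one_{J\setminus H}$. The rigid load is at most $3\eta\one$. Thus the lemma applies, and we assume that its conclusions hold. We discard every set $W_j$, and every set from the plan for $f$, that contains an item of some $K_T$. By~\eqref{eq:error} these are at most $\delta s$ sets.

Since $|\mathcal A|\le s$ and $b_0\le\delta s$, the plan for $f$ has weight at least $|\mathcal A|-b-\delta s$. We therefore retain at least $|\mathcal A|-b-3\delta s$ covering sets from it. We also obtain $b$ sets that contain no seed and have $h$-value at least $\theta-7\eps$. We call them \emph{kernels}. For $b<b_0$ they are the completed pinned bins. For $b\ge b_0$ they exist because $(1-\alpha)(1+\gamma/2)(1-\delta)^2\ge1$.

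\emph{Spare sets.} The sets $W_j$ are the spare sets, of the first kind for $ru_1$ and of the second kind for $ru$. The \emph{defect} of a spare set $W$ is $\E_Rf(R\mid W)$, where $R$ is a fresh copy of $R(u_1)$ or $R(u)$, respectively. By submodularity,
\[
f(R\mid W)\le f(R\setminus\Phi\mid W)+f(R)-f(R\setminus\Phi).
\]
Given $\Phi$, the set $W$ stochastically contains the union of $r/2$ independent copies of $R\setminus\Phi$. Successive copies have nonincreasing expected marginal values, whose sum is at most $1$. So the first term has mean at most $2/r$. The remaining difference has mean at most $3\eta$ by (F2). Hence the expected defect is at most $\eps/40$.

By Markov's inequality, with probability at least $0.9$, at least half of the spare sets of each kind have defect at most $\eps$. We estimate the defects and keep all these sets, and only sets of defect at most $2\eps$. After the discards above, at least $\kappa D_i/2-2\delta s$ sets of kind $i$ remain. For a remaining spare set $W$ and \emph{every} $S\subseteq J$ we have
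\begin{equation}\label{eq:complete}
f(S\cup W)\ge\E_Rf(S\cup R)-2\eps .
\end{equation}

\emph{Pairs.} Suppose $m_2>0$. Let $X$ be the set of heavy items in the output of Lemma~\ref{lem:round} or in some $K_T$. By part~(d) of that lemma, $X$ exceeds each of the three cardinality bounds of $\mathcal C$ by at most $d=5\delta s$. By~\eqref{eq:m2} we get $|X|\le2s'\le m_2/100$. Lemma~\ref{lem:match} gives a matching in $\mathcal G-X$ with at least $m_2-6\delta s$ edges, at most $6s'$ of which are not covering by themselves. A minimum-cost matching computation finds such a matching. By~\eqref{eq:complete}, one spare set of the first kind makes any edge covering. These spare sets contain only light items, and there are enough of them, since $6s'\le\kappa D_1/5\le\kappa D_1/2-2\delta s$.

\emph{The missing bins.} We now have a collection $\mathcal S$ of at least $m-b-9\delta s$ disjoint covering sets. Disjoint from them and from each other, we have the $b$ kernels and the spare sets of the second kind. By~\eqref{eq:error} and Lemma~\ref{lem:seed}, half the number of these spare sets is at least
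\[
\kappa D_2/4-\delta s\ge b+18\delta s .
\]
By~\eqref{eq:complete}, each of them forms a covering set together with any seed or any kernel.

If at least half of these spare sets contain a seed, then those are covering by themselves. Adding them to $\mathcal S$ gives at least $m$ covering sets.

Otherwise we keep only the spare sets without a seed. We use $b$ of them to complete the kernels, which consumes no seed. There are at least $m-b$ seeds, one in each bundle outside $\mathcal B$. So as long as $|\mathcal S|<m-b$, either some seed lies in no set of $\mathcal S$, or some set of $\mathcal S$ contains two seeds. In the first case we add the free seed together with a spare set. In the second case we replace the set by two new sets, each consisting of one of its seeds and a spare set. Each step increases $|\mathcal S|$ by one and uses at most two spare sets, so $18\delta s$ spare sets suffice. Together with the completed kernels, we obtain $m$ disjoint covering sets.

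For the correct guesses, the algorithm succeeds with probability at least $3/4$. It guesses a constant number of items and numbers, and every step takes polynomial time. We repeat it $n$ times for each guess and return the best solution found. The theorem follows from Observation~\ref{obs:single} after rescaling $\eps$.
\end{proof}

\section{Inapproximability in the Value Oracle Model}\label{sec:hard}

The following argument uses the hidden partition idea of Mirrokni, Schapira, and Vondr\'ak~\cite{MSV}. It shows that Theorem~\ref{thm:main} is tight.

\begin{theorem}[cf.~\cite{MSV}]
For every $\eps>0$ there is a number $m$ of bins such that any algorithm achieving the ratio $1-1/e+\eps$ with probability at least $1/2$ needs $2^{\Omega(n)}$ value queries.
\end{theorem}
\begin{proof}
Choose $\sigma>0$ with $\theta/(1-\sigma)<\theta+\eps$, and let $m\ge(2/\sigma)\ln(1/\sigma)$. Define $\psi(x)=e^{-x}$ on $[0,\sigma]$ and $\psi(x)=e^{-\sigma}(1+\sigma-x)$ on $[\sigma,1]$. This function is positive, decreasing, convex, and at most $e^{-x}$. Partition $n=mq$ items uniformly at random into sets $T_1,\dots,T_m$ of size $q$, and let
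\[
f(S)=\min\Bigl\{1-\sigma,\ 1-\prod_{i=1}^m\psi\bigl(|S\cap T_i|/q\bigr)\Bigr\},\qquad f_0(S)=\min\bigl\{1-\sigma,\ 1-e^{-|S|/q}\bigr\}.
\]
The properties of $\psi$ make $f$ monotone and submodular. Since $\psi(1)\le\sigma$, we have $\OPT=1-\sigma$.

Fix a set $S$. If $|S|\ge\sigma n/2$, then $f(S)=f_0(S)=1-\sigma$. Otherwise, by Hoeffding's inequality, we have $|S\cap T_i|\le\sigma q$ for all $i$ with probability at least $1-me^{-\sigma^2q/2}$, and then again $f(S)=f_0(S)$.

Fix the random bits of the algorithm, run it on $f_0$, and regard its smallest output set as one more query. Unless it makes $2^{\Omega(n)}$ queries, all answers agree with $f$ with probability more than $1/2$. The smallest set has at most $q$ items, so in this event its value is at most $\theta<(\theta+\eps)\OPT$.
\end{proof}

\end{document}
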